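\documentclass[aps,pre,reprint,twocolumn]{revtex4-1}
\usepackage{amsmath,amssymb}

\begin{document}

\title{Percolation analysis of the massless intermediate phase for the six-state Villain clock model on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the square-lattice six-state clock model with the Villain interaction has a massless phase between its ordered and disordered phases.
On an open interval of temperatures around the self-dual point, the magnetization vanishes and the spin correlation lies between $1/(2r^2)$ and ${\rm const.}\times(\ln r/r)^{1/9}$.
The two transition temperatures are therefore distinct, and the correlation exponent obeys $\eta\ge 1/9$, the value predicted at the lower transition.
The proof compares two cluster representations and reduces to finitely many explicit inequalities.
For the cosine interaction we obtain the bound on $\eta$ only conditionally, and the existence of the phase remains unproved.
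\end{abstract}

\maketitle

\section{Introduction}

The two-dimensional $q$-state clock model is expected to have three phases when $q\ge5$.
The middle one has no long-range order and has algebraically decaying correlations, and it ends at two Berezinskii-Kosterlitz-Thouless (BKT) transitions $T_{c1}<T_{c2}$~\cite{JKKN,EPS}.
For $q=6$ on the square lattice, this picture rests on numerical work.
Ueda {\it et al.}~\cite{Ueda} obtained $T_{c1}=0.694(3)$ and $T_{c2}=0.908(3)$ for the cosine interaction, with $\eta=0.09(1)$ at $T_{c1}$ against the predicted $1/9$.
Monte Carlo (MC) simulations give the same phase structure for the Villain interaction~\cite{Surungan}.

Proofs on the square lattice have required larger $q$, as shown in Table~\ref{tab:status}.
Elitzur, Pearson, and Shigemitsu~\cite{EPS} showed that the Villain clock model has an intermediate phase once its self-dual temperature $2\pi/q$ lies below the transition of the continuous model.
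Fr\"ohlich and Spencer~\cite{FS} established the phase for sufficiently large $q$.
The percolation argument of Lammers~\cite{Lammers} later led to explicit bounds for the continuous models~\cite{AHPS,vEL}.
The massless range $T\le\frac23\ln2$ of Ref.~\cite{AHPS} yields $q\ge14$.
Such arguments need two percolation processes that cannot cross~\cite{Lammers,GL}, and the sites of degree four of the square lattice are the obstacle.
We know of no earlier proof for $q=6$ on this lattice.

\begin{table*}
\caption{Results on the intermediate phase of square-lattice clock models.}
\label{tab:status}
\begin{tabular}{lllll}
\hline\hline
 & Interaction & Method & $q$ & Result\\
\hline
Li {\it et al.}~\cite{Li} & cosine & tensor network & 6 & $T_{c1}=0.6901(4)$, $T_{c2}=0.9127(5)$\\
Ueda {\it et al.}~\cite{Ueda} & cosine & tensor network & 6 & $T_{c1}=0.694(3)$, $T_{c2}=0.908(3)$\\
Surungan {\it et al.}~\cite{Surungan} & Villain & MC & 6 & $T_{c1}=0.826(5)$, $T_{c2}=1.326(5)$\\
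Fr\"ohlich and Spencer~\cite{FS} & Villain & proof & large & $T_{c1}<T_{c2}$\\
Refs.~\cite{EPS,AHPS} combined & Villain & proof & $\ge14$ & $T_{c1}<T_{c2}$\\
\hline
This work & Villain & proof & 6 & $T_{c1}<\pi/3<T_{c2}$, and $\eta\ge1/9$ near $\pi/3$\\
\hline\hline
\end{tabular}
\end{table*}

Here we treat $q=6$.
The spins are $h\in\mathbb Z_6=\{-2,\dots,3\}$, with angles $\theta=\pi h/3$.
A bond with spin difference $k$ has the Villain weight
\begin{equation}
w_T(k)=\sum_{n\in\mathbb Z}x^{(k+6n)^2},\qquad x=e^{-\pi^2/18T}.
\end{equation}
By Poisson summation, its Fourier transform is proportional to $w_{T^*}$, where $TT^*=T_{\rm SD}^2$ and $T_{\rm SD}=\pi/3$.
Let $G(r)=\langle\cos(\theta_0-\theta_r)\rangle$ be the correlation along a lattice axis, in the infinite-volume limit with free boundaries.
We prove that there are $\delta>0$ and $K<\infty$ such that, for $|T-T_{\rm SD}|\le\delta$, the spontaneous magnetization is zero and
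\begin{equation}
\frac1{2r^2}\le G(r)\le K\left(\frac{\ln r}{r}\right)^{1/9}\qquad(r\ge2).
\label{eq:main}
\end{equation}
Define $T_{c1}$ as the infimum of the temperatures without magnetization, and $T_{c2}$ as the supremum of those without exponential decay.
Then $T_{c1}<T_{\rm SD}<T_{c2}$.
We stress that the interaction is the Villain one, not the cosine one of Ref.~\cite{Ueda}.
No simulation enters the argument.

In Sec.~\ref{sec:cluster}, we bound an interface free energy by a crossing probability.
In Sec.~\ref{sec:compare}, we dominate the clusters by a model of independent cells, and in Sec.~\ref{sec:cross} we show that the crossing probability is at most $1/2$.
Equation~(\ref{eq:main}) is derived in Sec.~\ref{sec:eta}, and Sec.~\ref{sec:summary} discusses what is left open.

\section{Cluster representation}
\label{sec:cluster}

\subsection{Cells and blocks}

We rotate the lattice by $45^\circ$, so that one sublattice forms the corners of square cells and the other forms their centers.
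Consider $L\times L$ cells with all boundary corners fixed to $0$, and an even positive bond weight $w$.
Let $Z$ be the partition function.
For a cell side $s$ on the top boundary and a side $s'$ on the bottom boundary, let $Z_{ss'}$ be the partition function in which the boundary spins to the left of $s$ and $s'$ are changed to $1$.
Our aim up to the end of Sec.~\ref{sec:cross} is
\begin{equation}
\sum_{s,s'}\frac{Z_{ss'}}{Z}\ge\frac12
\label{eq:key}
\end{equation}
for all $L$ and all $w$ in a fixed neighborhood $\mathcal U$ of $w_{T_{\rm SD}}$.

Summing out a center spin gives the cell weight
\begin{equation}
W(h_1,\dots,h_4)=\sum_{k\in\mathbb Z_6}\prod_{i=1}^4w(h_i-k).
\end{equation}
It is invariant under permutations, common shifts, and $h\to-h$.
At $T_{\rm SD}$, the weights $w(0),\dots,w(3)$ are $1.000000$, $0.592387$, $0.123375$, and $0.017967$.
The sixteen resulting values of $W$ are in Table~\ref{tab:W}.

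\begin{table}
\caption{Values of $10^3W$ at $T_{\rm SD}$.}
\label{tab:W}
\begin{tabular}{lr|lr|lr|lr}
\hline\hline
0000&1246.756&0011&712.537&0112&437.841&0024&26.560\\
0001&827.063&0022&154.047&0013&64.823&0123&89.540\\
0002&252.369&0033&22.012&0113&106.447&0124&26.168\\
0003&71.492&0012&290.819&0023&38.962&0134&15.935\\
\hline\hline
\end{tabular}
\end{table}

Following Wolff~\cite{Wolff}, we use the reflection $h\to1-h$.
Its orbits are the three {\it letters} $z=\{0,1\}$, $m=\{-1,2\}$, and $y=\{-2,3\}$.
A spin is specified by its letter and by a sign, which records whether it belongs to $\{0,-1,-2\}$.
We expand
\begin{equation}
W=\sum_{C}n_C\,{\bf 1}[\text{the signs agree on }C],
\label{eq:FK}
\end{equation}
where $C$ is empty or a set of at least two corners, and $n_C$ depends only on the letters.
This is an Edwards-Sokal expansion~\cite{ES} on cells, in the spirit of the one on triangles in Ref.~\cite{GL}.

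The expansion is not unique, and we choose that of Table~\ref{tab:n}.
The entries $7$ and $5.4$ are fixed, and the omitted coefficients are zero.
The others are the unique solution of the linear equations~(\ref{eq:FK}), one for each sign pattern.
They depend continuously on $w$, so they stay positive in a small neighborhood $\mathcal U$.

\begin{table*}
\caption{Coefficients $10^3n_C$ at $T_{\rm SD}$. A set $C$ is named by its letters. The other six classes follow by exchanging $z$ and $y$, which is the symmetry $h\to-2-h$.}
\label{tab:n}
\begin{tabular}{lrllr}
\hline\hline
Letters & Empty & \ Each pair & Each triple & All four\\
\hline
$zzzz$&712.54& &$zzz$: 114.53&76.12\\
$zzzm$&252.37&\ $zm$: 38.45&$zzm$: 108.57&133.63\\
$zzzy$&57.82&\ $zy$: 7&$zzy$: 34.62,\ $zzz$: 13.67&56.00\\
$zzmm$&89.54&\ $mm$: 64.51&$zmm$: 136.77,\ $zzm$: 16.91&251.13\\
$zzmy$&20.77&\ $zm$: 5.4,\ $my$: 18.19\ \ &$zmy$: 45.18,\ $zzy$: 5.79,\ $zzm$: 33.26&111.65\\
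$zzyy$&15.94&\ $yy$: 6.08&$zyy$: 16.95,\ $zzy$: 23.03&52.08\\
$zmmm$&38.96& &$mmm$: 213.41,\ $zmm$: 25.86&497.11\\
$zmmy$&15.94&\ $mm$: 10.62&$zmm$ and $mmy$: 79.89,\ $zmy$: 10.23&231.04\\
$mmmm$&22.01& &$mmm$: 49.48&1026.82\\
\hline\hline
\end{tabular}
\end{table*}

Given the corner spins, each cell independently selects a compatible $C$ with probability $n_C/W$.
A nonempty $C$ with spins in $\{0,-1,-2\}$ is a {\it red block}, and it connects its corners.
The same construction applied to $-h$ defines {\it blue blocks}.

\subsection{Crossings and interfaces}

The sides $s$ and $s'$ divide the boundary into a left arc and a right arc.
If red blocks do not connect the arcs, reflect all spins connected to the left arc.
This is a weight-preserving bijection onto the configurations of spins and sets $C$ counted by $Z_{ss'}$.
Hence $Z_{ss'}/Z$ is the probability that the arcs are not connected.

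Suppose that there is no red crossing from the left side of the box to the right side.
Let $a$ and $b$ be the rightmost top and bottom corners in the cluster of the left side, and take $s$ and $s'$ just to their right.
Each cell has at most one block, so by planarity a red path between the two arcs meets this cluster.
The cluster would then reach the right arc, which is impossible.
Therefore
\begin{equation}
1-P(\text{red crossing})\le\sum_{s,s'}Z_{ss'}/Z .
\end{equation}
A blue crossing from top to bottom has the same probability as the red crossing, by symmetry.
Equation~(\ref{eq:key}) thus follows if, for every configuration $h$ of the corners,
\begin{equation}
P(\text{red crossing}\,|\,h)+P(\text{blue crossing}\,|\,h)\le1 .
\label{eq:quenched}
\end{equation}
We fix $h$ in the next two sections.

\section{Comparison with independent cells}
\label{sec:compare}

In the comparison model, each cell is independently red with a probability $A$ and blue otherwise.
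A red cell has an independent {\it link} to each of its corners, open with a probability $\rho$.
We put $\rho=1$ at corners with spin $-1$ or $-2$, which we call negative, and $\rho=0$ at corners with spin $1$, $2$, or $3$.
At a zero corner, $\rho$ is given by Table~\ref{tab:rho} in terms of the {\it side spins}, which are the spins of the two adjacent corners of the cell.
A cell with four zeros is called {\it flat}.

\begin{table}
\caption{Link probability $\rho$ at a zero corner, symmetric in the two side spins. The starred entry is replaced by $0.729$ in a flat cell and by $0.67$ in the cell $(0,0,0,-1)$.}
\label{tab:rho}
\begin{tabular}{r|cccccc}
\hline\hline
 &$-2$&$-1$&$0$&$1$&$2$&$3$\\
\hline
$-2$&0.8&0.78&0.837&0.78&0.707&0.78\\
$-1$& &0.78&0.729&0.707&0.589&0.7508\\
$0$& & &$0.707^*$&0.694&0.53&0.707\\
$1$& & & &0.6&0.25&0.66\\
$2$& & & & &0.25&0.25\\
$3$& & & & & &0.707\\
\hline\hline
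\end{tabular}
\end{table}

We impose $A(-h)=1-A(h)$.
We take $A=1$ if only red blocks are possible.
We take $A=1/2$ if no block is possible, or if the unordered list of spins is invariant under $h\to-h$.
By Table~\ref{tab:n}, four lists remain up to this symmetry, and we set
\begin{equation}
A=\begin{cases}
0.7123&(0,0,0,-1),\\
0.58&(0,0,-2,1),\ \text{zeros adjacent},\\
0.54&(0,0,-2,1),\ \text{zeros opposite},\\
0.7&(0,-1,-1,1),\ (0,-1,-1,2).
\end{cases}
\end{equation}

For disjoint nonempty sets $I$ and $J$ of corners of a cell, we claim that
\begin{align}
&P(\text{a red block meets both }I\text{ and }J)\nonumber\\
&\quad\le A\Bigl[1-\prod_{i\in I}(1-\rho_i)\Bigr]\Bigl[1-\prod_{j\in J}(1-\rho_j)\Bigr].
\label{eq:dom}
\end{align}
We may assume that $I$ and $J$ contain only zero and negative corners.
In the checks below, left-hand sides are rounded up and right-hand sides are rounded down.

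If both sets contain a negative corner, the right-hand side is $A$.
The cases with $A<1$ and a possible red block are $(-1,-1,1,1)$, $(0,-1,-1,1)$, and $(0,-1,-1,2)$.
They give $0.419<0.5$, $0.693<0.7$, and $0.399<0.7$.

Otherwise, we may take $I$ to consist of zeros.
Let $p_1$ be the probability that a given zero belongs to a red block.
In a cell with two zeros, let $p_2$ be the probability that the block contains a zero and a negative corner, and $p_3$ that it contains both zeros.
For cells with at most two zeros, Eq.~(\ref{eq:dom}) follows from
\begin{align}
&p_1\le A\rho_i,\qquad p_3\le A\rho_1\rho_2,\nonumber\\
&p_2\le A[1-(1-\rho_1)(1-\rho_2)].
\label{eq:p}
\end{align}
Table~\ref{tab:check} verifies these for every cell with $p_1>0$.
For example, $(0,-1,-1,3)$ has the letters $zmmy$, and $p_1=n_{zmm}/W=79.89/106.447$.

\begin{table}
\caption{Both sides of Eq.~(\ref{eq:p}), listed by the nonzero spins, with $\bar k=-k$. Each right-hand side is the minimum over the arrangements of the spins around the cell.}
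\label{tab:check}
\begin{tabular}{ll|ll}
\hline\hline
One zero&$p_1$&One zero&$p_1$\\
\hline
$\bar1\bar1\bar1$&$0.695<0.78$&$\bar2\bar21$&$0.436<0.78$\\
$\bar1\bar1\bar2$&$0.757<0.78$&$\bar1\bar12$&$0.399<0.412$\\
$\bar1\bar2\bar2$&$0.778<0.78$&$\bar1\bar22$&$0.392<0.589$\\
$\bar2\bar2\bar2$&$0.717<0.8$&$\bar2\bar22$&$0.219<0.707$\\
$\bar1\bar13$&$0.7505<0.7508$&$\bar111$&$0.133<0.18$\\
$\bar1\bar23$&$0.708<0.7508$&$\bar211$&$0.108<0.18$\\
$\bar2\bar23$&$0.457<0.78$&$\bar113$&$0.207<0.33$\\
$\bar1\bar11$&$0.471<0.494$&$\bar133$&$0.467<0.707$\\
$\bar1\bar21$&$0.565<0.707$&$\bar233$&$0.108<0.707$\\
\hline
\end{tabular}

\begin{tabular}{llll}
Two zeros&$p_1$&$p_2$&$p_3$\\
\hline
$\bar1\bar1$&$0.592<0.729$&$0.79<0.92$&$0.400<0.531$\\
$\bar1\bar2$&$0.693<0.729$&$0.87<0.95$&$0.519<0.608$\\
$\bar2\bar2$&$0.748<0.8$&$0.86<0.96$&$0.638<0.64$\\
$\bar13$&$0.597<0.707$&$0.68<0.92$&$0.514<0.515$\\
$\bar23$&$0.592<0.707$&$0.60<0.95$&$0.5911<0.5917$\\
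$\bar11$&$0.336<0.347$&$0.43<0.45$&$0.248<0.249$\\
$\bar21$&$0.392<0.402$&$0.46<0.51$&$0.326<0.328$\\
$\bar12$&$0.159<0.222$&$0.16<0.36$&$0.1589<0.1595$\\
$\bar22$&$0.219<0.265$&$0.22<0.45$&$0.219<0.221$\\
\hline\hline
\end{tabular}
\end{table}

The cells with three or four zeros are checked as follows.
\begin{itemize}
\item For a flat cell, two single corners give $0.245<0.265$. One corner against two or three gives $0.3367<0.3377$. Two against two gives $0.4285<0.4292$.
\item For $(0,0,0,-1)$ with the negative corner in $J$, the sizes $|I|=1,2,3$ give $0.4707<0.4772$, $0.6484<0.6485$, and $0.6949<0.6950$. With zeros only, one against one gives $0.293<0.347$, and one against two gives $0.425<0.442$.
\item For $(0,0,0,-2)$, we have $0.579<0.591$ if either set is a single zero, and $0.771<0.95$ otherwise.
\item For $(0,0,0,1)$ and $(0,0,0,3)$, we have $0.13848<0.13856$ and $0.192<0.249$. The cell $(0,0,0,2)$ has no red block.
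\end{itemize}
Every inequality is strict unless its left-hand side vanishes identically or its right-hand side is $1$.
Hence Eq.~(\ref{eq:dom}) holds, with the same $A$ and $\rho$, throughout a small enough $\mathcal U$.

We now replace the cells one at a time, as in the substitution method~\cite{Wierman}.
Fix the state of all other cells, and suppose that they contain no crossing.
Let $I$ and $J$ be the corners of the chosen cell that are connected to the left and right sides of the box.
A crossing occurs exactly when this cell connects $I$ to $J$.
By Eq.~(\ref{eq:dom}), the replacement does not lower its probability.
Thus $P(\text{red crossing}\,|\,h)\le P_0$, where $P_0$ is the red crossing probability of the comparison model.

\section{Exclusion of red and blue crossings}
\label{sec:cross}

Two red cells are now joined if they have open links to a common corner.
Red and blue paths can cross only at a zero corner whose four cells alternate in color.
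We could exclude this if every $\rho$ at a zero corner were at most $1/\sqrt2$, but some are larger.
We therefore weaken the joins at such corners and compensate by strengthening harmless ones.
This is an explicit form of the enhancement argument of Aizenman and Grimmett~\cite{AG}.

\subsection{Interpolation}

For a cell $N$ and an interior zero corner $v$ of it, define
\begin{equation}
g^0_N=\begin{cases}
0.016&\text{if $N$ is flat},\\
0.023&\text{for side spins }\{0,-1\}\text{ and }A_N<1,\\
0&\text{otherwise}.
\end{cases}
\end{equation}
We put $g_N=g_N^0-0.008$ if $g_N^0>0$ and a cell sharing with $N$ a side from $v$ to another zero has $\rho=0.837$ at $v$.
Otherwise $g_N=g_N^0$.
Let $\gamma_N(t)=4g_N(1-t)^3$ for a flat cell, and $\gamma_N(t)=3g_N(1-t)^2$ for any other.

Consider either diagonal pair of cells $\{X,Y\}$ at $v$, and let $N$ and $N'$ be the other two cells.
For $0\le t\le1$, set
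\begin{equation}
c(t)=\rho_X\rho_Y-\int_0^t(\gamma_N+\gamma_{N'})\,dt' ,
\end{equation}
which is positive since $0.25^2>0.046$.
We attach two further independent variables to the diagonal.
\begin{itemize}
\item A {\it bypass} is open with probability $t$. It joins $X$ and $Y$ when they and at least one of $N,N'$ are red.
\item A {\it gate} is open with probability $c(t)/\rho_X\rho_Y$. When $N$ and $N'$ are both blue, the links of $X$ and $Y$ join them only if the gate is open.
\end{itemize}
Let $P_t$ be the resulting crossing probability.
We show that $dP_t/dt\ge0$.

Let $\Xi$ be the following event.
The cells $X,Y$ are red and $N,N'$ are blue.
After deleting the joins at $v$, there is no crossing, but $X$ and $Y$ are connected to opposite sides (left and right) of the box.
By Russo's formula, the gate contributes $-(\gamma_N+\gamma_{N'})P(\Xi)$ to $dP_t/dt$, and the bypass contributes the probability that it is pivotal.
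It is enough to prove
\begin{equation}
P(\text{bypass pivotal},\,N\text{ red},\,N'\text{ blue})\ge\gamma_NP(\Xi),
\label{eq:AG}
\end{equation}
because exchanging $N$ and $N'$ gives a disjoint event.

\subsection{Local estimate}

Assume $g_N>0$.
We condition on the colors of the cells other than $N$, and on all variables at corners outside $N$.
At a zero corner $u\ne v$ of $N$, let $D$ be the cell diagonal to $N$ and let $F,F'$ be the other two.
If $u$ is interior, $F,F'$ are red, and $D$ is blue, we reveal only whether $F$ and $F'$ are joined at $u$ when $N$ is blue.
We call $u$ {\it delicate} if they are not.
At any other $u$, we reveal everything except the link of $N$ and the bypass and gate of $\{N,D\}$.

This information decides whether $\Xi$ occurs when $N$ is blue, and we assume that it does.
The unrevealed variables at different corners remain independent.
Below, clusters are those obtained with $N$ blue and the joins at $v$ deleted.
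We now make $N$ red, which has the relative probability $A_N/(1-A_N)$ and destroys no join.
The bypass at $v$ is then pivotal unless the other new joins connect the clusters of $X$ and $Y$.

Call $u$ {\it quiet} if new joins at $u$ can arise only through the link of $N$, and this link can reach at most one cluster.
If $u$ is not delicate, it suffices that the bypass of $\{N,D\}$ is closed, which has probability $1-t$.
A boundary corner is always quiet.
If $u$ is delicate, it suffices that the bypass of $\{F,F'\}$ is closed and that their links are not both open.
This has the conditional probability
\begin{equation}
(1-t)\,\frac{1-\rho_F\rho_{F'}}{1-c_{FF'}(t)} .
\label{eq:quiet}
\end{equation}

Suppose that the new joins away from $v$ connect neither $N$ nor $X$ to $Y$.
They also stay disconnected from $Y$ at $v$ if the link of $Y$ is closed, or if the links of $X$ and $N$ are both closed.
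The probability of this is
\begin{equation}
\varphi=1-\rho_Y\bigl[1-(1-\rho_X)(1-\rho_N)\bigr].
\end{equation}

First let $N$ be flat, so that $A_N=1/2$.
At its corners, $c_{FF'}\ge\rho_F\rho_{F'}-0.039$ and $\rho_F\rho_{F'}\le0.837^2$.
Thus Eq.~(\ref{eq:quiet}) is at least $0.884(1-t)$, and all three corners $u$ are quiet with probability at least $0.690(1-t)^3$.
The three links of $N$ there then miss the cluster of $X$ or that of $Y$ with probability at least $1-0.729(1-0.271^2)>0.324$.
We name the cells so that the cluster of $Y$ is missed.

Both $X$ and $Y$ have a side spin $0$, so each of $\rho_X,\rho_Y$ is either at most $0.729$ or equal to $0.837$.
Hence $\varphi\ge0.324$ when $g_N=0.016$, and $\varphi\ge0.199$ when $g_N=0.008$.
The products are at least $0.072(1-t)^3$ and $0.044(1-t)^3$, respectively.
Both are at least $\gamma_N$, which proves Eq.~(\ref{eq:AG}) for flat cells.

Next let $N$ have the side spins $\{0,-1\}$, and let $X$ be the cell that shares the corner with spin $-1$.
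Since $A_N<1$, the fourth spin of $N$ is $0$, $1$, or $2$.
The only negative corner of $N$ therefore joins it to the cluster of $X$ alone.

At each $u$, no new join reaches the cluster of $Y$ with probability at least $(1-t)(1-\rho_N)$, where $\rho_N$ is taken at $u$.
If $u$ is not delicate, we make it quiet and close the link of $N$.
If $u$ is delicate and that cluster contains both or neither of $F,F'$, closing the link suffices.
If it contains only $F$, we close the bypass of $\{F,F'\}$ together with either the link of $F$ or both other links.
This has the conditional probability
\begin{equation}
(1-t)\,\frac{(1-\rho_N)(1-\rho_F\rho_{F'})+\rho_N(1-\rho_F)}{1-c_{FF'}(t)} .
\end{equation}
It is large enough because $c_{FF'}\ge\rho_F\rho_{F'}-0.046$ and $\rho_N(1-\rho_F)\ge0.53\times0.163>0.046$.

For the fourth spins $0$, $1$, and $2$, the product of these bounds with $A_N/(1-A_N)$ is
\begin{align}
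&\tfrac{0.7123}{0.2877}\times0.33\times0.271\,(1-t)^2,\nonumber\\
&0.306\,(1-t),\qquad\tfrac{0.42}{0.58}\times0.47\,(1-t),
\end{align}
respectively.
Each is at least $0.2214(1-t)^2$.
At $v$ we have $\rho_N=0.729$ and $\rho_X\le0.78$, while $\rho_Y$ is at most $0.729$ or equals $0.837$.
Hence $\varphi\ge0.314$ when $g_N=0.023$, and $\varphi\ge0.212$ when $g_N=0.015$.
In both cases $0.2214\,\varphi>3g_N$.
This completes the proof of Eq.~(\ref{eq:AG}), and so $P_0\le P_1$.

\subsection{Coupling of the two colors}

We repeat the construction for $-h$, and mark its quantities with a tilde.
Since $A(-h)=1-A(h)$, the two constructions can share the coloring of the cells.
Let $\tau$ be the odd function on $\mathbb Z_6$ with $\tau(-1)=0.064$ and $\tau(-2)=0.217$.
For a cell with $A>0$ and side spins $k,k'$, each entry of Table~\ref{tab:rho} satisfies
\begin{equation}
\rho^2-2\tilde g^0+0.016\,{\bf 1}[\rho=0.837]\le\tfrac12+\tau(k)+\tau(k').
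\label{eq:budget}
\end{equation}
The term $\tilde g^0$ is needed only for flat cells, where $0.729^2-0.032<0.5$, and for side spins $\{0,1\}$, where $0.694^2-0.046<0.436$.

Consider a zero corner with $X,Y$ red and $N,N'$ blue.
At $t=1$, the probabilities of the red and blue joins obey
\begin{align}
c&\le\tfrac12(\rho_X^2+\rho_Y^2)-g_N-g_{N'},\nonumber\\
\tilde c&\le\tfrac12(\tilde\rho_N^2+\tilde\rho_{N'}^2)-\tilde g_X-\tilde g_Y .
\end{align}
A link with $\rho=0.837$ has exactly one side spin $0$, so it lowers at most one $g$.
The indicator in Eq.~(\ref{eq:budget}) accounts for this.
Each of the four spins adjacent to the corner is a side spin of one red cell and of one blue cell, so the terms in $\tau$ cancel.
Summing Eq.~(\ref{eq:budget}) over the four cells gives $c+\tilde c\le1$.

We can therefore sample the two joins so that they never occur together, independently at each such corner.
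At a nonzero corner, at most one color has open links.
Finally, we join all cells of equal color that share a side, which only increases the crossing probabilities.
Red and blue paths are now disjoint plane curves, so the two crossings exclude each other.
This proves Eq.~(\ref{eq:quenched}), and hence Eq.~(\ref{eq:key}).

\section{Correlation function and exponent $\eta$}
\label{sec:eta}

Choose $\delta,\epsilon>0$ so that $\mathcal U$ contains $w_{T^*}$ and $w_T(k)e^{J(-1)^k}$ whenever $|T-T_{\rm SD}|\le\delta$ and $0\le J\le\epsilon$.
The second weight couples the Ising variables $\sigma=(-1)^h=\cos3\theta$.
Let $M_k(R)=\langle\cos k\theta_0\rangle$ at $J=0$, with all spins at maximum-norm distance at least $R$ fixed to $0$.

\subsection{Correlation inequalities}

We need three known inequalities, and include their short derivation by duplication~\cite{Ginibre,MMP} for the present weights.
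Take two copies $\theta=\phi-\phi'$ and $\theta'=\phi+\phi'$.
At each site, $\phi$ and $\phi'$ are multiples of $\pi/6$ of equal parity, and every pair $(\theta,\theta')$ is covered twice.
At a fixed site with $\theta=0$, we put $\phi=\phi'=\theta'/2$.

Call a function {\it positive} if it is a positive semidefinite kernel in $(\phi,\phi')$ for each assignment of parities.
Products of positive functions are positive, and their total sums are nonnegative.
The duplicated Villain weight is positive, since it equals $\sum_{p=0,1}f_p(\nabla\phi)f_p(\nabla\phi')$ with
\begin{equation}
f_p(u)=\sum_{j\in p+2\mathbb Z}e^{-(u+\pi j)^2/T}.
\end{equation}
For any integer vector $n$, the functions $\cos n\cdot\theta\pm\cos n\cdot\theta'$ are positive by the addition formulas.
So is the duplicated Ising factor, by expanding the exponential.
So is $1\pm\sigma_a\sigma'_a$, which is nonnegative and depends only on the parity.

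First, $\cos n'\cdot\theta\,(\cos n\cdot\theta-\cos n\cdot\theta')$ is positive.
Thus $\langle\cos n\cdot\theta\rangle$ is nonnegative, and it does not decrease when the weight is multiplied by an even function with nonnegative Fourier coefficients.
This is Ginibre's inequality.
It covers adding bonds, fixing spins to $0$, and raising $J$.

Second, $(\sigma_a\sigma_b-\sigma'_a\sigma'_b)(1\pm\sigma_b\sigma_b')$ is positive.
Give the copies the boundary conditions of $Z$ and $Z_{ss'}$, and write $\mu_a=\langle\sigma_a\rangle$ and $\mu'_a=\langle\sigma'_a\rangle$.
We obtain the inequality of Lebowitz~\cite{Lebowitz},
\begin{equation}
\langle\sigma_a\sigma_b\rangle-\langle\sigma'_a\sigma'_b\rangle\ge|\mu_a\mu'_b-\mu'_a\mu_b| .
\label{eq:Leb}
\end{equation}

Third, give both copies the boundary condition that defines $M_k$.
The matrix $B_{nn'}=\langle\cos n\phi_0\cos n'\phi'_0\rangle$ is positive semidefinite, and $B_{j+k,k-j}=M_jM_k$.
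The Cauchy-Schwarz inequality gives $M_j^2M_k^2\le M_{j+k}M_{k-j}$, which is due to Regev and Stephens-Davidowitz~\cite{RSD}.
The choices $(j,k)=(1,1)$ and $(1,2)$ yield
\begin{equation}
M_1^9\le M_3 .
\label{eq:nine}
\end{equation}

\subsection{Lower bound}

Expand the bond weights of $Z_{ss'}$ and $Z$ at temperature $T^*$ in Fourier series.
By this Kramers-Wannier transformation, their ratio is $\langle\cos(\theta_s-\theta_{s'})\rangle$ at temperature $T$.
The dual spins sit on the cell sides, which form a piece of a square lattice with free boundaries.
By Ginibre's inequality, the ratio is at most the infinite-volume correlation.

The separation of $s$ and $s'$ along the axes of this lattice is $(L+j,L-j)$ for some integer $j$.
The Villain weight has a positive Fourier transform, so the free state is reflection positive through both sites and bonds~\cite{FILS}.
Its correlation at separation $(r_1,r_2)$ is therefore $\int\lambda^{|r_1|}e^{ipr_2}d\nu(\lambda,p)$, with $\nu\ge0$ and $0\le\lambda\le1$.
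Hence each of the $L^2$ terms of Eq.~(\ref{eq:key}) is at most $G(L)$, and $G(L)\ge1/(2L^2)$.

\subsection{Upper bound}

We adapt the surface-tension argument of Bricmont, Lebowitz, and Pfister~\cite{BLP}.
Let $\Phi(J)=\ln(Z/Z_{ss'})\ge0$.
By Eq.~(\ref{eq:key}), we can choose $s,s'$ with $\Phi(\epsilon)\le\ln(2L^2)$.
The derivative $d\Phi/dJ$ is the sum over the bonds of the left-hand side of Eq.~(\ref{eq:Leb}).

Ginibre's inequality gives $\mu_a\ge M_3(2L)$, which we may assume to be nonzero.
The ratio $\mu'_a/\mu_a$ is $-1$ on the left side of the box and $1$ on the right side.
The $L$ rows of cells provide $L$ bond-disjoint paths between these sides.
Summing Eq.~(\ref{eq:Leb}) along them gives $d\Phi/dJ\ge2LM_3(2L)^2$.
With Eq.~(\ref{eq:nine}), we find
\begin{equation}
M_1(2L)^{18}\le M_3(2L)^2\le\frac{\ln(2L^2)}{2\epsilon L}.
\end{equation}
The spontaneous magnetization $\lim_RM_1(R)$ therefore vanishes.
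For $r\ge4L$, fixing the spins outside two boxes around $0$ and $r$ gives $G(r)\le M_1(2L)^2$.
This completes the proof of Eq.~(\ref{eq:main}).

The last step extends to the cosine weight $e^{\beta\cos\nabla\theta}$ with $\beta=1/T$.
Its duplicate is $e^{2\beta uu'}$, where $u=\cos\nabla\phi$ takes finitely many values.
This kernel is strictly positive definite in $u$, so
\begin{equation}
[1-\kappa(4u^2-1)(4u'^2-1)]\,e^{2\beta uu'}
\end{equation}
is positive for some $\kappa>0$, uniformly on compact intervals of $\beta>0$.
Multiplying it by $2\sin\nabla\phi\sin\nabla\phi'$ shows that $d\Phi/d\beta\ge\kappa\,d\Phi/dJ$ at $J=0$.
Suppose that $\min_{s,s'}\Phi=O(\ln L)$ at some temperature $T_0$.
Integrating in $\beta$ then gives the upper bound of Eq.~(\ref{eq:main}) for the cosine model at every $T>T_0$, with $K$ depending on $T$.
The BKT theory predicts this hypothesis for all $T_0\ge T_{c1}$, but we have not proved it.

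\section{Conclusions and Discussions}
\label{sec:summary}

We have proved that the six-state Villain clock model on the square lattice has an open interval of temperatures with zero magnetization and with power-law bounds on the correlation from both sides.
A single transition between the ordered and disordered phases, whether continuous or of first order, is thereby excluded.
Any exponent defined by $G(r)=r^{-\eta+o(1)}$ on this interval obeys $\eta\ge1/9$.
The number $1/9$ comes from Eq.~(\ref{eq:nine}) and the linear growth of the interface cost, with no assumption of a Gaussian scaling limit.

The result has clear limits.
The width $\delta$ comes from continuity and from small margins, so it is far below the numerical width in Table~\ref{tab:status}.
We have not located the transitions or established their essential singularities.
The comparison also fails for the cosine interaction.
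Our flat cell requires $W(0,0,1,1)/W(0,0,0,0)>0.57$, while this ratio is about $0.50$ for the cosine weight at $T=0.8$.
Summing out larger cells may close that gap, and is a natural problem for a computer-assisted proof.

\end{document}
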